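\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[hidelinks]{hyperref}

\newcommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}[1]{\mathbb{P}\left( #1 \right)}
\newcommand{\scal}[2]{\left\langle #1, #2 \right\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Hanner-type convexity of Rademacher sums\\ and sections of higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that the $p$-th moment of a Rademacher sum is a convex function of the $p$-th powers of its coefficients for $1 \leq p \leq 2$, and a concave one for $p \geq 2$. This strengthens a log-convexity theorem of Kalarickal, Rotunno, Singh and Tkocz and proves the conjectured Hanner inequality for many functions. We also extend their theorem on hyperplane sections to block sections of higher codimension and confirm their conjecture on negative moments, with the optimal range of exponents in every dimension $d \geq 3$.
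\end{abstract}

\section{Introduction and results}

For two vectors in a Hilbert space, the average of $\|f+g\|^2$ and $\|f-g\|^2$ is determined by their lengths. In $L_p$, with $p$-th powers in place of squares, this is no longer so, and Hanner showed in \cite{Ha} that collinear vectors are extremal. The corresponding statement for more vectors reads as follows. Let $\e_1, \e_2, \dots$ be independent Rademacher random variables, $\p{\e_j = \pm 1} = \frac12$. Then, conjecturally, all $f_1, \dots, f_n$ in a real $L_p$ space satisfy
\begin{equation}\label{eq:Hanner}
\E\Big\|\sum_{j=1}^n \e_jf_j\Big\|_p^p \geq \E\Big|\sum_{j=1}^n \e_j\|f_j\|_p\Big|^p, \qquad 1 \leq p \leq 2,
\end{equation}
and the opposite inequality when $p \geq 2$.

The cases $p=1,2$ are immediate and Schechtman settled $p \geq 3$ in \cite{Sch}. The full range was claimed in \cite{KOT}, but that argument has an error, see the last section of \cite{JT}. Jenkins and Tkocz in \cite{JT} proved versions with the signs replaced by random vectors uniform on spheres, and listed both ranges $1<p<2$ and $2<p<3$ for signs as open. As observed in \cite{Sch}, the question is whether the $1$-homogeneous function
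\begin{equation}\label{eq:Psi}
\Psi_p(x) = \E\left|x_1^{1/p}\e_1 + \dots + x_n^{1/p}\e_n\right|^p, \qquad x \in \R_+^n = [0,\infty)^n,
\end{equation}
is convex for $p \leq 2$ and concave for $p \geq 2$.

One of the two main results of Kalarickal, Rotunno, Singh and Tkocz (Theorem 3 in \cite{KRST}) is a multiplicative convexity of this function: for $p \geq 1$,
\begin{equation}\label{eq:Phi}
\Phi(t) = \log\E\Big|\sum_{j=1}^n e^{t_j}\e_j\Big|^p = \log\Psi_p(e^{pt_1}, \dots, e^{pt_n})
\end{equation}
is convex on $\R^n$. Ordinary convexity is the stronger property. Indeed, let $N\colon (0,\infty)^n \to (0,\infty)$ be $1$-homogeneous and nondecreasing in each variable, as $\Psi_p$ is. If $N$ is convex and $N(x) = N(y) = 1$, the AM-GM inequality gives
\begin{equation}\label{eq:AMGM}
N\big((x_j^{1-\lambda}y_j^\lambda)_{j \leq n}\big) \leq N\big((1-\lambda)x + \lambda y\big) \leq 1, \qquad 0 \leq \lambda \leq 1,
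\end{equation}
so, by homogeneity, $t \mapsto \log N(e^{t_1}, \dots, e^{t_n})$ is convex. Our main result provides this stronger property for $p \leq 2$, together with its counterpart for $p \geq 2$.

\begin{theorem}\label{thm:main}
For every $n \geq 1$, the function $\Psi_p$ defined in \eqref{eq:Psi} is convex on $\R_+^n$ when $1 \leq p \leq 2$ and concave when $p \geq 2$. In particular, Hanner's inequality \eqref{eq:Hanner} holds for any number of functions when $1 \leq p \leq 2$, and its reverse holds when $p \geq 2$.
\end{theorem}

Convexity fails for $0<p<1$, see Section \ref{sec:below1}. Our proof starts from Schechtman's formula for the Hessian. In \cite{Sch} and \cite{JT}, its terms are shown to have the same sign, which is false for random signs in the missing ranges. We instead bound the whole quadratic form by duality, using a test function built from commuting projections on the discrete cube.

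The other main result of \cite{KRST} (Theorem 1 therein) concerns a convex body $K$ in $\R^n$ which is $1$-symmetric, that is, invariant under permutations and sign changes of the coordinates. It says that $a \mapsto \frac{\|a\|_1}{|a|}\vol_{n-1}(K \cap a^\perp)$ is Schur concave on $\R_+^n \setminus \{0\}$, which identifies the chessboard cutting constant of B\'ar\'any and Frankl from \cite{BF}. Here $|\cdot|$ is the Euclidean norm, and a function is Schur concave if its value does not decrease when a vector is replaced by a convex combination of its permutations. The proof rests on Busemann's theorem from \cite{Bus}, which is specific to hyperplanes. We obtain a substitute in codimension $m$.

Fix $m \geq 1$ and a group $G$ of orthogonal maps of $\R^m$ acting transitively on the unit sphere; for $m=1$ this means $G = \{\pm 1\}$. We call a set or a distribution in $(\R^m)^n$ \emph{$G$-invariant} if it is preserved by $(x_1, \dots, x_n) \mapsto (Ux_1, \dots, Ux_n)$ for all $U \in G$. For a random vector $S$, we write $\|S\|_p = (\E|S|^p)^{1/p}$ when $p \neq 0$ and $\|S\|_0 = \exp\E\log|S|$. If $S$ has a log-concave density, we denote it by $f_S$.

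\begin{theorem}\label{thm:norm}
Let $(X_1, \dots, X_n)$ be a $G$-invariant random vector in $(\R^m)^n$ with a log-concave density and let $X_a = \sum_j a_jX_j$. Then each of the functions
\[
N_{-m}(a) = f_{X_a}(0)^{-1/m}, \qquad N_p(a) = \|X_a\|_p, \quad p > -m,
\]
with the value $0$ at $a=0$, is a norm on $\R^n$.
\end{theorem}

For $m=1$, this amounts to the theorems of Busemann ($p=-1$) and Berck ($p>-1$, see \cite{Be}), and for every $m$ the range $p>-1$ reduces to Berck's theorem. The case $m=2$, $p=-2$ is the complex Busemann theorem of Koldobsky, Paouris and Zymonopoulou from \cite{KPZ}. The remaining cases with $p<-1$ seem to be new; for $m=2$ they answer a question of Ellmeyer and Hofst\"atter, see Section \ref{sec:complex}.

For $n \geq 2$ and $a \in \R^n \setminus \{0\}$, consider the subspace $H_a = \{x \in (\R^m)^n, \ \sum_j a_jx_j = 0\}$ of codimension $m$ and set
\[
V_K(a) = \left(\frac{\|a\|_1}{|a|}\right)^m\vol_{m(n-1)}(K \cap H_a).
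\]

\begin{corollary}\label{cor:sections}
Let $K$ be a $G$-invariant convex body in $(\R^m)^n$. Then $V_K^{-1/m}$ is convex on the simplex $\{a \in \R_+^n, \ \|a\|_1 = 1\}$. If $K$ is also invariant under a transitive group of permutations of the $n$ blocks, then the maximum of $V_K$ over $\R_+^n \setminus \{0\}$ is attained at $(1, \dots, 1)$. If $K$ is invariant under all permutations of the blocks, then $V_K$ is Schur concave on $\R_+^n \setminus \{0\}$.
\end{corollary}

The last assertion with $m=1$ contains Theorem 1 of \cite{KRST}. For product bodies, Schur concavity alone also follows from the peakedness comparisons of Proschan \cite{Pr} and of Olkin and Tong \cite{OT}.

Finally, it was conjectured in Section 3.2 of \cite{KRST} that for independent $\xi_j$ uniform on the sphere $S^2$ and $0 < q \leq 1$, the function $t \mapsto -\log\E|\sum_j e^{t_j}\xi_j|^{-q}$ is convex. This is the case $d=3$, $p=-q$ of the next result.

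\begin{corollary}\label{cor:spheres}
Let $d \geq 3$, $n \geq 2$, $p > 1-d$ and let $\xi_1, \dots, \xi_n$ be independent and uniform on the unit sphere of $\R^d$. The following are equivalent:
\begin{itemize}
\item[(i)] $p \geq 2-d$,
\item[(ii)] $a \mapsto \|\sum_j a_j\xi_j\|_p$ is a norm on $\R^n$,
\item[(iii)] $t \mapsto \log\|\sum_j e^{t_j}\xi_j\|_p$ is convex on $\R^n$.
\end{itemize}
\end{corollary}

For $d=3$, only \eqref{eq:AMGM} and the theorems of Busemann and Berck are needed. Statement (iii) for $2-d \leq p<0$ can also be derived from the logarithmic Brunn-Minkowski inequality, a proof of which was recently presented in the preprint \cite{OAI}. We make no use of that work.

The two results on which Theorem \ref{thm:norm} depends are stated next. For the first one in this generality, see Section 2.5 of \cite{BGVV}.

\begin{theorem}[Ball, \cite{Ball}]\label{thm:Ball}
Let $q>0$ and let $g\colon \R^k \to \R_+$ be log-concave, integrable and positive near the origin. Then $x \mapsto \left(\int_0^\infty g(ux)u^{q-1}\dd u\right)^{-1/q}$, with the value $0$ at $x=0$, is convex on $\R^k$.
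\end{theorem}

\begin{theorem}[Berck, \cite{Be}]\label{thm:Berck}
Let $p>-1$, $p \neq 0$ and let $L$ be an origin-symmetric convex body in $\R^n$. Then $a \mapsto \left(\int_L |\scal{a}{x}|^p \dd x\right)^{1/p}$ is a norm on $\R^n$.
\end{theorem}

Section 2 contains the proofs. In Section 3, we quantify the gain over the convexity of \eqref{eq:Phi}, pass to vector-valued summands and to exponents below $1$, and treat complex $L_p$-intersection bodies.

\section{Proofs}

\subsection{Proof of Theorem \ref{thm:main}}

The function $\Psi_2$ is linear and $\Psi_1$ is convex by the triangle inequality, so let $p>1$, $p \neq 2$. Then $\Psi_p$ is continuous on $\R_+^n$ and $C^1$ on $(0,\infty)^n$. Call $x \in (0,\infty)^n$ \emph{regular} if none of the $2^n$ sums $\sum_j \pm x_j^{1/p}$ vanishes. Regular points are dense and $\Psi_p$ is smooth near them. On a segment joining two regular points, each of these sums is real-analytic and not identically zero, so all but finitely many points of the segment are regular. It therefore suffices to find the sign of the Hessian at regular points.

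Fix a regular point $x$ and a direction $v \in \R^n$. Write $a_j = x_j^{1/p}$, $v_j = pT_jx_j$ and
\[
X = \sum_j a_j\e_j, \qquad Y = \sum_j T_ja_j\e_j, \qquad W = \sum_j T_j^2a_j\e_j.
\]
Since $\sum_j (x_j+sv_j)^{1/p}\e_j = X + sY - \frac{p-1}{2}s^2W + O(s^3)$ and $X$ never vanishes, we get
\begin{equation}\label{eq:Hess}
\frac{\dd^2}{\dd s^2}\Big|_{s=0}\Psi_p(x+sv) = p(p-1)\E\big[|X|^{p-2}D\big],
\end{equation}
where
\begin{equation}\label{eq:D}
D = Y^2 - XW = -\sum_{i<j}(T_i-T_j)^2a_ia_j\e_i\e_j.
\end{equation}
This is the formula used in \cite{Sch, JT}. Note that $\E D = 0$. The key is to replace the weight $|X|^{p-2}$ with a truncation of $|X|^{-1}$.

\medskip
\noindent\textbf{Claim.} For every $r>0$, we have $\displaystyle\E\left[\frac{D}{\max\{|X|,r\}}\right] \geq 0$.
\medskip

Granted the claim, we use the following identities, valid for $u>0$:
\begin{align*}
u^{p-2} &= (p-1)(2-p)\int_0^\infty \frac{1}{\max\{u,r\}}\,r^{p-2}\dd r, && 1<p<2,\\
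u^{p-2} &= (p-1)(2-p)\int_0^\infty \left(\frac{1}{\max\{u,r\}} - \frac1r\right)r^{p-2}\dd r, && p>2.
\end{align*}
As $\E D = 0$, in both cases
\[
\E\big[|X|^{p-2}D\big] = (p-1)(2-p)\int_0^\infty \E\left[\frac{D}{\max\{|X|,r\}}\right]r^{p-2}\dd r.
\]
Thus \eqref{eq:Hess} is nonnegative for $p<2$ and nonpositive for $p>2$, as required.

To deduce \eqref{eq:Hanner}, let $f_1, \dots, f_n \in L_p(\mu)$, not all zero, and put $h = (|f_1|^p, \dots, |f_n|^p)$. The two sides of \eqref{eq:Hanner} are $\int \Psi_p(h)\dd\mu$ and $\Psi_p(\int h \,\dd\mu)$. Since $\Psi_p$ is $1$-homogeneous, they are compared by Jensen's inequality, applied to $h/\sum_j h_j$ and the probability measure proportional to $(\sum_j h_j)\dd\mu$.\hfill$\square$

\begin{proof}[Proof of the claim]
We regard random variables as functions on $\{-1,1\}^n$. Let
\[
M = \max\{|X|,r\}, \qquad F = \frac{X}{M}, \qquad w_j = a_j\E[\e_jF].
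\]
The function $F$ is odd, $|F| \leq 1$, and $|F| = 1$ wherever $M>r$. Moreover, $\E[XW/M] = \E[FW] = \sum_j T_j^2w_j$, so our task is to show that
\begin{equation}\label{eq:goal}
\E\left[\frac{Y^2}{M}\right] \geq \sum_j T_j^2w_j.
\end{equation}
By \eqref{eq:D}, adding the same constant to all the $T_j$ does not change $D$, so we may assume that they are nonnegative.

For $A \subset \{1, \dots, n\}$, let $\sigma_A$ be the map of the cube which changes the signs of the coordinates in $A$, and let
\[
P_Af = \frac{f - f\circ\sigma_A}{2}, \qquad Z_A = P_AF.
\]
The $\sigma_A$ are commuting measure-preserving involutions, so the $P_A$ are commuting orthogonal projections in $L_2$. We shall need three properties, valid for all sets $A$ and $B$:
\begin{align}
\E[\e_jZ_A] &= \mathbf{1}_{\{j \in A\}}\E[\e_jF], \label{eq:P1}\\
Z_A + Z_{A^c} &= F, \label{eq:P2}\\
\E[MZ_AZ_B] &\geq 0. \label{eq:P3}
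\end{align}
The first holds because $P_A$ is self-adjoint and $P_A\e_j = \mathbf{1}_{\{j \in A\}}\e_j$. The second holds because $F$ is odd, whence $F\circ\sigma_{A^c} = -F\circ\sigma_A$. For the third, we split
\[
\E[MZ_AZ_B] = r\E[Z_AZ_B] + \E[(M-r)Z_AZ_B].
\]
The product $P_AP_B$ is an orthogonal projection, so $\E[Z_AZ_B] = \E[(P_AP_BF)^2] \geq 0$. At a point where $M>r$, we have $F^2 = 1$, hence
\[
FZ_A = \frac{1 - F\cdot(F\circ\sigma_A)}{2} \geq 0,
\]
and likewise $FZ_B \geq 0$. Therefore $Z_AZ_B = (FZ_A)(FZ_B) \geq 0$ at such a point, which proves \eqref{eq:P3}.

Using \eqref{eq:P2}, then \eqref{eq:P3} with $MF = X$, and then \eqref{eq:P1}, we obtain
\begin{equation}\label{eq:pair}
\E[MZ_AZ_B] = \E[MZ_AF] - \E[MZ_AZ_{B^c}] \leq \E[XZ_A] = \sum_{j \in A}w_j.
\end{equation}
Now consider the level sets $A(s) = \{j, \ T_j > s\}$ and the test function
\[
Z = \int_0^\infty Z_{A(s)}\dd s
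\]
(a finite linear combination of the $Z_A$, since $Z_\varnothing = 0$). By \eqref{eq:P1}, $\E[\e_jZ] = T_j\E[\e_jF]$, so
\[
\E[YZ] = \sum_j T_j^2w_j.
\]
The level sets are nested, so we can apply \eqref{eq:pair} with $A$ the smaller and $B$ the larger of $A(s)$, $A(s')$. This yields
\[
\E[MZ^2] \leq \int_0^\infty\!\!\int_0^\infty \sum_{j \in A(s) \cap A(s')}w_j \ \dd s\,\dd s' = \sum_j T_j^2w_j.
\]
Taking the expectation of the pointwise inequality $Y^2/M \geq 2YZ - MZ^2$ gives \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:norm}}

We use standard facts about log-concave densities (see, e.g. \cite{BGVV}): the class is closed under surjective linear maps, and such a density is bounded by $Ce^{-c|x|}$ for some $C,c>0$ and is positive and continuous near its barycentre. We choose upper semicontinuous versions, which inherit the symmetries of the distribution pointwise. Each $\E X_j$ is fixed by $G$, so it is $0$. Consequently, $N_p(a)$ is positive and finite for $a \neq 0$ and $p \geq -m$. Since $N_p(\lambda a) = |\lambda|N_p(a)$, only convexity is in question.

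\medskip
\noindent\emph{Case $p=-m$.} Let $a,b \in \R^n$ be linearly independent and let $h$ be the density of $(X_a,X_b)$ on $\R^m\times\R^m$. By a change of variables, for $(s,t) \neq (0,0)$,
\[
f_{sX_a+tX_b}(0) = \int_{\R^m}h(ty,-sy)\dd y.
\]
The function $h$ is $G$-invariant and $G$ is transitive on the sphere, so the integrand depends only on $|y|$. Let $g(s,t) = h(te_1,-se_1)$ and let $\kappa_m$ be the volume of the unit ball in $\R^m$. In polar coordinates,
\[
N_{-m}(sa+tb) = \left(m\kappa_m\int_0^\infty g(us,ut)u^{m-1}\dd u\right)^{-1/m}.
\]
Since $g$ is log-concave on $\R^2$, integrable and positive near $0$, Theorem \ref{thm:Ball} shows that this is a convex function of $(s,t)$. Thus $N_{-m}$ is a norm.

\medskip
\noindent\emph{Case $p=-q$ with $0<q<m$.} Let $\eta$ be uniform on the unit ball of $\R^m$, independent of the $X_j$. For $\rho \neq 0$, the density of $X_a + \rho\eta$ at $0$ equals $\kappa_m^{-1}|\rho|^{-m}\p{|X_a| \leq |\rho|}$. By the previous case applied to $(X_1, \dots, X_n, \eta)$, there is a norm $\Lambda$ on $\R^n\times\R$ such that
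\[
\Lambda(a,\rho) = |\rho|\,\p{|X_a| \leq |\rho|}^{-1/m}, \qquad \rho \neq 0.
\]
This norm is even in $\rho$, so its unit ball has the form $\{(a,\rho), \ a \in L, \ |\rho| \leq \tau(a)\}$, where $L$ is an origin-symmetric convex body and $\tau\colon L \to \R_+$ is concave with $\tau(0) = 1$. As $m-q>0$, the function $g = \frac{1}{m-q}\tau^{m-q}\mathbf{1}_L$ satisfies the assumptions of Theorem \ref{thm:Ball}. It can be written as
\[
g(a) = \int_0^\infty \mathbf{1}_{\{\rho^m \leq \p{|X_a| \leq \rho}\}}\,\rho^{m-q-1}\dd\rho.
\]
For $a \neq 0$, Fubini's theorem and the substitution $u = \rho/r$ give
\begin{align*}
\int_0^\infty g(ua)u^{q-1}\dd u &= \int_0^\infty\!\!\int_0^\infty \mathbf{1}_{\{\rho^m \leq \p{|X_a| \leq r}\}}\,\rho^{m-1}r^{-q-1}\dd\rho\,\dd r\\
&= \frac1m\int_0^\infty \p{|X_a| \leq r}r^{-q-1}\dd r = \frac{1}{mq}\E|X_a|^{-q}.
\end{align*}
Hence $N_{-q}$ is convex, by Theorem \ref{thm:Ball}.

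\medskip
\noindent\emph{Case $p \geq 0$.} Let $p>0$; the case $p=0$ follows by taking a limit. By transitivity, the distribution of $(\scal{X_j}{\theta})_{j \leq n}$ is the same for all unit vectors $\theta$. In particular, its log-concave density $h$ on $\R^n$ is even. Averaging over $\theta$ and then using polar coordinates, we find a constant $c = c(m,p)>0$ with
\[
\E|X_a|^p = c\int_{\R^n}|\scal{a}{x}|^ph(x)\dd x = c\int_L|\scal{a}{x}|^p\dd x,
\]
where $L$ is now the star body with the radial function $\omega \mapsto \left((n+p)\int_0^\infty h(u\omega)u^{n+p-1}\dd u\right)^{1/(n+p)}$. It is origin-symmetric, and convex by Theorem \ref{thm:Ball}, so Theorem \ref{thm:Berck} applies.\hfill$\square$

\begin{remark}
For $m \geq 2$, evenness cannot replace $G$-invariance. Take $m=n=2$ and let $X_1, X_2$ be independent, each with the density $\frac14\mathbf{1}_{\{|x| \leq 1\}}e^{-|y|}$ on $\R^2$. Then $N_{-2}(1,s) = 2\sqrt{1+s}$ for $0 \leq s \leq 1$, which is not convex.
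\end{remark}

\subsection{Proof of Corollary \ref{cor:sections}}

Let $(X_1, \dots, X_n)$ be uniform on $K$. The map $x \mapsto \frac{1}{|a|}\sum_j a_jx_j$ has kernel $H_a$ and is an isometry of $H_a^\perp$ onto $\R^m$. Therefore
\[
f_{X_a}(0) = \frac{\vol_{m(n-1)}(K \cap H_a)}{|a|^m\vol_{mn}(K)}, \qquad\text{that is,}\qquad V_K(a)^{-1/m} = \vol_{mn}(K)^{-1/m}\frac{N_{-m}(a)}{\|a\|_1}.
\]
Convexity on the simplex follows from Theorem \ref{thm:norm}. A permutation of the blocks which preserves $K$ also preserves $V_K$. Hence $V_K(b) \geq V_K(a)$ whenever $a$ is in the simplex and $b$ is a convex combination of the images of $a$ under such permutations. The average of these images over a transitive group is $(\frac1n, \dots, \frac1n)$. Since $V_K$ is $0$-homogeneous, both remaining assertions follow.\hfill$\square$

\subsection{Proof of Corollary \ref{cor:spheres}}

Assume (i) and put $m = d-2$. We use the well-known passage from spheres to balls (see, e.g. \cite{KK}): the projection $\eta_j$ of $\xi_j$ onto the first $m$ coordinates is uniform on the unit ball of $\R^m$. For $a \neq 0$, the sum $S = \sum_j a_j\xi_j$ is rotationally invariant and almost surely nonzero. Thus its projection $S' = \sum_j a_j\eta_j$ has the same distribution as $|S|\eta$, with $\eta$ uniform on that ball and independent of $S$. Consequently, $\|S'\|_p = \|\eta\|_p\|S\|_p$ for $p>-m$, and by monotone convergence,
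\[
f_{S'}(0) = \lim_{x \to 0}\kappa_m^{-1}\E\left[|S|^{-m}\mathbf{1}_{\{|S| \geq |x|\}}\right] = \kappa_m^{-1}\E|S|^{-m}.
\]
Theorem \ref{thm:norm} for $(\eta_1, \dots, \eta_n)$ gives (ii).

The norm in (ii) is even in each variable, hence nondecreasing in each variable on $\R_+^n$. So (iii) follows from \eqref{eq:AMGM}.

Finally, suppose that $p<2-d$. Taylor's expansion of $|x|^p$ about a unit vector, where its Laplacian equals $p(p+d-2)$, gives
\[
\log\|\xi_1 + s(\xi_2 + \dots + \xi_n)\|_p = \frac{(n-1)(p+d-2)}{2d}s^2 + O(s^3), \qquad s \to 0.
\]
With $s = e^u$, this tends to $0$ through negative values as $u \to -\infty$. A convex function with a finite limit at $-\infty$ is nondecreasing, so (iii) fails.\hfill$\square$

\section{Concluding remarks}

\subsection{The curvature of $\Phi$}

Let $p>1$ and let $t$ be a point at which none of the sums $\sum_j \pm e^{t_j}$ vanishes. For $\Phi$ from \eqref{eq:Phi}, $\pi = \frac1p\nabla\Phi(t)$ is a probability vector, by monotonicity and homogeneity. For $T \in \R^n$, put $\Var_\pi(T) = \sum_j \pi_jT_j^2 - (\sum_j \pi_jT_j)^2$ and $Q(T) = \scal{\nabla^2\Phi(t)T}{T}$. Theorem 3 of \cite{KRST} says that $Q \geq 0$. We have
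\begin{align*}
Q(T) &\geq p^2\Var_\pi(T), && 1<p \leq 2,\\
p\Var_\pi(T) \leq Q(T) &\leq p^2\Var_\pi(T), && p \geq 2.
\end{align*}
Indeed, for $r>0$, along the curve $t_j(s) = t_j + \frac1r\log(1+rsT_j)$ each $e^{rt_j(s)}$ is affine in $s$, and the second derivative of $e^{r\Phi/p}$ at $s=0$ equals
\[
\frac rp e^{r\Phi(t)/p}\big(Q(T) - pr\Var_\pi(T)\big).
\]
The bounds with $p^2$ are Theorem \ref{thm:main} ($r=p$) and the bound with $p$ is the triangle inequality ($r=1$). For $p>2$, the latter is attained at $n=2$, $t=0$, $T=(1,-1)$, so in that range the lower bound cannot be improved.

\subsection{Vector-valued and dependent summands}

The class of convex functions is closed under averaging, so Theorem \ref{thm:main} carries over to other distributions.

\begin{corollary}\label{cor:uncond}
Let $p \geq 1$ and let $X_1, \dots, X_n$ be random vectors in $\R^d$ with finite $p$-th moments such that $(\pm X_1, \dots, \pm X_n)$ has the same distribution for all choices of signs. Then $x \mapsto \E|\sum_j x_j^{1/p}X_j|^p$ is convex on $\R_+^n$ when $p \leq 2$ and concave when $p \geq 2$.
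\end{corollary}

\begin{proof}
Let $\theta$ be uniform on the unit sphere, independent of the $X_j$. There is $c>0$ such that $|y|^p = c\E|\scal{y}{\theta}|^p$ for all $y \in \R^d$. Inserting independent random signs, we see that the function equals $c\E\Psi_p\big(x_1|\scal{X_1}{\theta}|^p, \dots, x_n|\scal{X_n}{\theta}|^p\big)$.
\end{proof}

For $p \leq 2$, this strengthens the corollaries of \cite{KRST} on independent symmetric random variables and on coefficients in a Hilbert space. It also covers the vectors uniform on the circle with $1<p<2$, the case conjectured in \cite{JT}.

Similarly, if $(f_j)$ is a $1$-unconditional sequence in a real $L_p(\mu)$, then $\|\sum_j x_j^{1/p}f_j\|_p^p = \int\Psi_p(x_1|f_1|^p, \dots, x_n|f_n|^p)\dd\mu$. Every such sequence is thus $p$-convex with constant $1$ for $1 \leq p \leq 2$ and $p$-concave with constant $1$ for $p \geq 2$. For $p \geq 3$, this is due to Schechtman, \cite{Sch}.

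\subsection{Exponents below $1$}\label{sec:below1}

For $0<p<1$, the function $\Psi_p(1,x) = 1 + \frac{p(p-1)}{2}x^{2/p} + o(x^{2/p})$ falls below its tangent at $x=0$, so it is not convex. For complex signs there is no such obstruction.

\begin{theorem}\label{thm:Steinhaus}
Let $0<p \leq 2$ and let $\xi_1, \dots, \xi_n$ be independent and uniform on the unit circle in $\C$. Then $x \mapsto \E|\sum_j x_j^{1/p}\xi_j|^p$ is convex on $\R_+^n$.
\end{theorem}

\begin{proof}
By taking limits, it suffices to show that $\E u(\sum_j x_j^{1/p}\xi_j)$ is convex on $(0,\infty)^n$ for $u(z) = (|z|^2+\delta)^{p/2}$, $\delta>0$. Define $X, Y, W$ as in the proof of Theorem \ref{thm:main}, with $\xi_j$ in place of $\e_j$, and let $H$ be the Hessian of $u$ at $X$, viewed as a quadratic form on $\C = \R^2$. The second derivative in the direction $v$ is
\[
\E\big[H(Y) + (1-p)\scal{\nabla u(X)}{W}\big].
\]
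By rotational invariance, $\E u(\sum_j e^{isT_j}a_j\xi_j)$ does not depend on $s$. Differentiating it twice gives $\E\scal{\nabla u(X)}{W} = \E H(iY)$. Up to a common positive factor, the eigenvalues of $H$ are $1$ and $\lambda = 1 + (p-2)\frac{|X|^2}{|X|^2+\delta} \in [p-1,1]$. Up to the same factor, those of $y \mapsto H(y) + (1-p)H(iy)$ are then $\lambda + 1 - p$ and $1 + (1-p)\lambda$, and both are nonnegative.
\end{proof}

We have not been able to decide whether, in analogy with Corollary \ref{cor:spheres}, $\|\sum_j a_j\xi_j\|_p$ is a norm when $d=2$ and $0 \leq p<1$.

\subsection{Complex $L_p$-intersection bodies}\label{sec:complex}

Let $K$ be a convex body in $\C^n$ invariant under multiplication by complex numbers of modulus $1$. Let $h_C$ be the support function of a convex body $C \subset \C$ with $0$ in its interior, and let $x \cdot u$ denote the Hermitian product. Ellmeyer and Hofst\"atter in \cite{EH} introduced the body $\mathrm{I}_{C,p}K$ with the Minkowski functional
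\[
u \mapsto \left(\int_K h_C(x \cdot u)^p\dd x\right)^{1/p}.
\]
For $-2<p<-1$, they proved that its interior is pseudo-convex and asked whether it is convex.

\begin{corollary}
For such $K$ and $C$, the body $\mathrm{I}_{C,p}K$ is convex for all $-2<p<-1$.
\end{corollary}

\begin{proof}
Let $X$ be uniform on $K$. Averaging over the circle shows that the functional is a constant multiple of $\|X \cdot u\|_p$. If $u,v$ are linearly independent over $\C$, the pair $(X \cdot u, X \cdot v)$ satisfies the assumptions of Theorem \ref{thm:norm} with $m=2$ and $G$ the group of rotations. Hence $\|X \cdot (u+v)\|_p \leq \|X \cdot u\|_p + \|X \cdot v\|_p$. For linearly dependent $u,v$, this holds by homogeneity.
\end{proof}

\end{document}
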